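\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\mcl}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\tD}{\widetilde D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\pen}{\mathsf t}
\newcommand{\sW}{\mathsf W}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\acr}{across}
\DeclareMathOperator{\aro}{around}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title{Polynomial rate of convergence for\\ Liouville first passage percolation}
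\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Liouville first passage percolation (LFPP) with parameter $\xi>0$ is the Riemannian distance $D_h^\ep$ with length element $e^{\xi h_\ep^*}|dz|$, where $h_\ep^*$ is the Gaussian free field smoothed at scale $\ep$. After division by the median crossing distance $\fa_\ep$, it is known to converge in probability to the Liouville quantum gravity metric.

For every $\xi>0$, we prove that $\fa_\ep$ is asymptotic to a constant times a power of $\ep$, as conjectured by Ding and Gwynne. We also prove that LFPP, divided by this power, converges almost surely with an error which is polynomially small in $\ep$. In the subcritical phase the error bound is locally uniform. In the critical and supercritical phases it holds at all points whose thickness is below the threshold for singular points.
\end{abstract}

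\tableofcontents

\section{Introduction}

\subsection{Definition of Liouville first passage percolation}

Fix $\xi>0$. Throughout, $h$ is a whole-plane Gaussian free field (GFF), $h_r(z)$ is its average on $\partial B_r(z)$, and $h_1(0)=0$. Let $h_\ep^*$ be the convolution of $h$ with $(\pi\ep^2)^{-1}e^{-|z|^2/\ep^2}$. \emph{Liouville first passage percolation} (LFPP) is the metric
\[
D_h^\ep(u,v):=\inf_{P:u\to v}\int_0^1e^{\xi h_\ep^*(P(t))}|P'(t)|\,dt ,
\]
where $P$ ranges over piecewise $C^1$ paths. Let $\fa_\ep$ be the median of the least $D_h^\ep$-length of a path in $[0,1]^2$ joining its two vertical sides.

Ding and Gwynne~\cite{DGtight} showed that $\fa_\ep=\ep^{1-\xi Q+o(1)}$ for some $Q=Q(\xi)>0$. The cases $Q>2$, $Q=2$ and $Q<2$ are called \emph{subcritical}, \emph{critical} and \emph{supercritical}. The main theorem of~\cite{DGtight} is that $\fa_\ep^{-1}D_h^\ep$ is tight in the \emph{lower semicontinuous topology}. In this topology, $f_n\to f$ means that for each $(u,v)$,
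\begin{itemize}
\item[(A)] $\liminf f_n(u_n,v_n)\ge f(u,v)$ for every sequence $(u_n,v_n)\to(u,v)$;
\item[(B)] $f_n(u_n,v_n)\to f(u,v)$ for some such sequence.
\end{itemize}
They later proved~\cite{DGuniq} that $\fa_\ep^{-1}D_h^\ep$ converges in probability. The limit $D_h$ is the \emph{Liouville quantum gravity} (LQG) metric. The subcritical case had been settled in~\cite{DDDF,GMuniq}.

Call $\limsup_{r\to0}h_r(z)/\log r^{-1}$ the \emph{thickness} of $z$. Points of thickness greater than $Q$ are \emph{singular}, that is, at infinite $D_h$-distance from all other points. Points of thickness less than $Q$ are not singular~\cite[Proposition 1.11]{Pfe}.

\subsection{Main results}

\begin{thm}\label{thm-conv}
For each $\xi>0$ there is $\kappa_*\in(0,\infty)$ such that the following is true as $\ep\to0$.
\begin{enumerate}
\item $\fa_\ep=(\kappa_*+o(1))\,\ep^{1-\xi Q}$.
\item Almost surely, $\mathbf D^\ep:=\kappa_*^{-1}\ep^{\xi Q-1}D_h^\ep$ converges to $D_h$ in the lower semicontinuous topology. Hence so does $\fa_\ep^{-1}D_h^\ep$.
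\end{enumerate}
\end{thm}

Since $D_h^\ep$ is finite, any bound for $|\mathbf D^\ep-D_h|$ must blow up at singular points. For $\beta>0$ we therefore introduce the weight
\[
W_1(z):=\sup_{0<r\le1}r^{\xi Q-\beta}e^{\xi h_r(z)}\in(0,\infty].
\]

\begin{thm}\label{thm-rate}
For all $\xi,\beta>0$ there is $\alpha>0$ such that for each $R>1$, with probability $1-O(\delta^\alpha)$ as $\delta\to0$,
\begin{equation}\label{eqn-rate}
|\mathbf D^\ep(u,v)-D_h(u,v)|\le\ep^\alpha\big(W_1(u)+W_1(v)\big),\qquad\forall u,v\in B_R(0),\quad\forall\ep\in(0,\delta].
\end{equation}
\end{thm}

The weight is finite at each point of thickness less than $Q-\beta/\xi$. It is a.s.\ locally bounded if $\beta<\xi(Q-2)$, since $h_r\le(2+o(1))\log r^{-1}$ locally uniformly. Theorem~\ref{thm-rate} thus has the following consequences, almost surely.
\begin{itemize}
\item If $Q>2$, then $\sup_{u,v\in B_R(0)}|\mathbf D^\ep(u,v)-D_h(u,v)|=O(\ep^\alpha)$ for every $R$, with $\alpha=\alpha(\xi)>0$.
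\item For every $\xi>0$, $\mathbf D^\ep(u,v)\to D_h(u,v)$ at a polynomial rate for all pairs of points of thickness less than $Q$ simultaneously.
\end{itemize}

\begin{remark}
The constants $\kappa_*$ and $\alpha$ are not explicit. We do not prove a rate for the $o(1)$ in Theorem~\ref{thm-conv}, which concerns paths confined to a square. Nor does~\eqref{eqn-rate} cover points of thickness exactly $Q$, so it does not give uniform convergence when $Q=2$.
\end{remark}

\subsection{Connection to earlier work}

The first assertion of Theorem~\ref{thm-conv} was conjectured in~\cite{DGconst}, just after Theorem 1.11. That theorem places $\fa_\ep/\ep^{1-\xi Q}$ between constant multiples of $(\log\ep^{-1})^{-b}$ and $(\log\ep^{-1})^{b}$ for some $b=b(\xi)$. In the subcritical phase, Devlin~\cite{Dev} showed that $b$ can be taken arbitrarily small, and proved almost sure convergence without a rate. To our knowledge, Theorem~\ref{thm-rate} and even the estimate $\fa_\ep\asymp\ep^{1-\xi Q}$ are new for every $\xi$, and almost sure convergence is new for $Q\le2$.

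Our proof uses the convergence theorem of~\cite{DGuniq} and the confluence theorem of~\cite{DGconf}. Several of its ideas have precedents. Improving a bi-Lipschitz constant by forcing geodesics through favorable regions is the strategy of~\cite{GMuniq,DGuniq}. Section~\ref{sec-count} adapts the modification argument of van den Berg and Kesten~\cite{vdBK}, and is related to the counting argument in~\cite{DGuniq}. The fact that geodesics avoid points of thickness close to $Q$ comes from~\cite{Pfe}. Lemma~\ref{lem-stable} is a stability statement in the spirit of~\cite{AKM}; see~\cite{BK} for much stronger results when $Q>2$. The passage from a sequence of $\ep$'s to all $\ep$ follows~\cite{Dev}, and the induction on scales is in the spirit of quantitative homogenization~\cite{AS}.

\subsection{Outline}

Suppose that LFPP and $D_h$ agree up to a factor $1+x$. We show that after decreasing $\ep$ by a fixed factor and slightly changing the normalization, they agree up to $1+(1-c)x$, where $c>0$ does not depend on $x$.

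\textbf{Section~\ref{sec-prelim}} collects known results and regularity estimates. In \textbf{Section~\ref{sec-error}} we define the error, and show that it decays polynomially assuming one contraction estimate (Proposition~\ref{prop-contract}).

In \textbf{Section~\ref{sec-gates}} we construct \emph{gates}, local configurations in which all $D_h$-geodesics between two small loops merge. We prove that every nearly optimal path spends a positive fraction of its length in gates of any prescribed type of positive probability.

In \textbf{Section~\ref{sec-final}} we show that merging forces the difference of the two metrics across a gate to be nearly independent of the entrance and exit points. This holds to within a small multiple of $x$, although the gate does not depend on $x$. The difference has a fixed sign with positive probability, and this improves one of the two Lipschitz constants. Appendix~\ref{sec-app} contains two Gaussian estimates.

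\section{Preliminaries}\label{sec-prelim}

\subsection{Basic notation}

We write $A_{r,R}(z)=B_R(z)\setminus\ol{B_r(z)}$ and omit $z$ when $z=0$. For a length metric $d$, the internal metric on $U$ is $d(\cdot,\cdot;U)$. For an annulus $A$, $d(\acr A)$ is the distance between its boundary circles, and $d(\aro A)$ is the infimal length of a loop in $A$ separating them. Paths of finite length are parametrized by length.

An event is \emph{local to $U$} if it is determined by $h|_U$ modulo additive constant. All $\sigma$-algebras are completed, so events defined by the existence of points or paths are measurable. Unnamed constants $c,C$ may change from line to line.

Put $D=D_h$ and
\[
\kappa(\ep):=\ep^{\xi Q-1}\fa_\ep,\qquad \tD=D_h^{\ep,\kappa}:=\kappa^{-1}\ep^{\xi Q-1}D_h^\ep,\qquad w_\rho(z):=\rho^{\xi Q}e^{\xi h_\rho(z)} .
\]
We call $(\ep,\kappa)$ \emph{admissible} if $\ep\le1/100$ and $\kappa/\kappa(\ep)\in[1/4,4]$. Estimates in this section are uniform over admissible pairs.

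Define $\wh D$ like $\tD$, but with the kernel smoothly cut off at radius $\ep^{3/4}$ and renormalized to have mass one (cf.~\cite[Section 2.3]{DGconst}). Then $\wh D$-lengths in $U$ depend only on the field within distance $\ep^{3/4}$ of $U$. The difference of the two kernels and its derivatives are smaller than any power of $\ep$. So by the Borell--TIS inequality, outside an event of probability smaller than any power of $\ep$,
\begin{equation}\label{eqn-trunc}
\text{$\wh D$- and $\tD$-lengths of paths in $B_{10}$ agree up to a factor $1+\ep$.}
\end{equation}

\subsection{Results from earlier work}

\noindent\textbf{(F1)} $D_h^{\ep,\kappa(\ep)}\to D$ in probability in the lower semicontinuous topology, and $D$ is a lower semicontinuous length metric. Lengths in an open set $U$ are determined by $h|_U$. Adding a continuous function $f$ to $h$ multiplies the length element by $e^{\xi f}$. For fixed $z,r$, the field $g=h(z+r\,\cdot)-h_r(z)$ has the law of $h$, and
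\begin{equation}\label{eqn-scale}
D_h(z+r\cdot,z+r\cdot)=w_r(z)D_g,\qquad D_h^{\ep,\kappa}(z+r\cdot,z+r\cdot)=w_r(z)D_g^{\ep/r,\kappa}.
\end{equation}
See~\cite[Theorems 1.3 and 1.8]{DGuniq}; the second identity is a change of variables. It follows that $\kappa(\ep/r)/\kappa(\ep)\to1$ for fixed $r$. By~\cite[Proposition 4.2]{DGtight}, for each $\eta>0$,
\begin{equation}\label{eqn-potter}
C_\eta^{-1}r^\eta\le\kappa(\ep/r)/\kappa(\ep)\le C_\eta r^{-\eta},\qquad 0<\ep<r<1 .
\end{equation}

\noindent\textbf{(F2)} Almost surely, $D$-bounded sets are bounded, and the Euclidean metric is locally H\"older continuous with respect to $D$. Rational points are non-singular, and non-singular points are joined by geodesics~\cite[Theorem 1.3]{DGtight},~\cite[Propositions 1.10--1.12]{Pfe}. Geodesics between rational points are unique~\cite[Section 2]{DGconf}.

\medskip
\noindent\textbf{(F3)} Let $\mcl B_\tau^\bullet(o)$ be the closed $D$-ball of radius $\tau$ about $o$, together with the points which it disconnects from $\infty$. Almost surely, for rational $o$ and $0<t<\tau$, the geodesics from $o$ to rational points outside $\mcl B_\tau^\bullet(o)$ have finitely many restrictions to $[0,t]$. Indeed,~\cite[Theorem 1.7]{DGconf} says this for leftmost geodesics to $\partial\mcl B_\tau^\bullet(o)$, and unique geodesics are leftmost.

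\medskip
\noindent\textbf{(F4)} The distances across and around a fixed annulus have all positive and negative moments, both for $D$ and, uniformly in $\ep\le1$, for $\fa_\ep^{-1}D_h^\ep$. For $D$ this is~\cite[Proposition 1.8]{Pfe}. For LFPP built from the white-noise field $\Phi_{0,\log_2\ep^{-1}}$ it is~\cite[Propositions 3.2, 4.1 and 4.6]{DGtight}. It transfers to $h_\ep^*$ because, modulo additive constant, $h_\ep^*$ has the law of the white-noise field plus an independent copy of $h_1^*$. The constant has uniformly Gaussian tails, as one sees by integrating against a bump function.

\medskip
\noindent\textbf{(F5)} Fix $0<\mu_1<\mu_2<1$ and $a>0$. There is $p<1$ with the following property. Let $r_{k+1}\le\mu_1r_k$, and let $E_k$ be local to $A_{\mu_1r_k,\mu_2r_k}(z)$ with $\PP[E_k]\ge p$. Then at least half of $E_1,\dots,E_K$ occur, except with probability $O(e^{-aK})$~\cite[Lemma 3.1]{GMlocal}.

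\subsection{Bounds for distances around and across annuli}

\begin{lem}\label{lem-good}
For each $N$ there is $C_N\ge1$ such that the following holds. Call $\rho\in2^{\ZZ}$ \emph{good at $z$} if $d(\aro A_{\rho,2\rho}(z))\le C_Nd(\acr A_{\rho,2\rho}(z))$. Fix $z_0$ and $\rho_1<\rho_2\le1$. With probability $1-O((\rho_1/\rho_2)^N)$, every $z\in B_{\rho_2}(z_0)$ has at least $\frac14\log_2(\rho_2/\rho_1)$ good scales in $[\rho_1,\rho_2/2]$. Here $d=D$, or $d=\wh D$ with $\ep$ small and $\rho_1\ge\ep^{1/2}$.
\end{lem}
\begin{proof}
At each point $z'$ of a grid of mesh $\rho_1/10$, apply (F5) to the events that the distance around $A_{1.2\rho,1.8\rho}(z')$ is at most $C_N$ times the distance across it. By (F4), these have probability close to one. They imply that $\rho$ is good at each point of $B_{\rho_1/10}(z')$. Take a union bound.
\end{proof}

Good scales are used as follows. If $m$ is non-decreasing and $m(\rho)\le2C_N(m(2\rho)-m(\rho))$ at each good scale, then on the event of the lemma
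\begin{equation}\label{eqn-fill}
m(\rho_1)\le(\rho_1/\rho_2)^{\theta_N}m(\rho_2),
\end{equation}
where $\theta_N\in(0,1)$ depends only on $C_N$. Theorem~\ref{thm-rate} gets stronger as $\beta$ decreases, so from now on we fix $\beta\le\frac12\min\{\theta_{10^6},\xi Q\}$. Set
\[
W_\rho(z):=\sup_{0<\rho'\le\rho}(\rho/\rho')^\beta w_{\rho'}(z),\qquad\text{so that}\quad W_{\rho'}\le(\rho'/\rho)^\beta W_\rho\quad\text{for }\rho'\le\rho .
\]

\begin{lem}\label{lem-basic}
Fix $\eta\in(0,\beta/2]$ and $R\ge10$. There is a random $\Lambda\ge1$, with all moments bounded, such that the following holds with $\Lambda_\rho:=\Lambda\rho^{-\eta}$. Let $d\in\{D,\tD\}$, $z,u,v\in B_R$ and $\rho\le R$, with $\rho\ge\ep$ if $d=\tD$.
\begin{itemize}
\item[(a)] The following are within a factor $\Lambda_\rho$ of $w_\rho(z)$: the $d$-distances across and around $A_{\rho,2\rho}(z)$ and across $A_{\rho/2,4\rho}(z)$; the numbers $w_{\rho'}(z')$ with $|z-z'|\le10\rho$ and $\rho'/\rho\in[\frac1{10},10]$; and, when $\rho=\ep$, the number $\kappa^{-1}\ep^{\xi Q}e^{\xi h_\ep^*(z)}$.
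\item[(b)] If $|u-v|\le\rho$, then $d(u,v)\le C\Lambda_\rho(W_\rho(u)+W_\rho(v))$.
\item[(c)] Let $\rho\le R/4$ and $\mathsf e:=C\Lambda_\rho(W_{4\rho}(u)+W_{4\rho}(v))$. Then $d(u,v)\le d(\ol{B_\rho(u)},\ol{B_\rho(v)})+\mathsf e$, and a $d$-geodesic from $u$ to $v$ spends time at most $\mathsf e$ in $B_\rho(u)\cup B_\rho(v)$.
\end{itemize}
\end{lem}
\begin{proof}
For (a), consider finitely many annuli of fixed shapes at each dyadic scale $\rho$ and each point of a grid of mesh $\rho/100$. By (F4), \eqref{eqn-scale}, \eqref{eqn-potter} and Gaussian tail bounds, each relevant ratio and its inverse has $p$th moment $O(\rho^{-p\eta/2})$. For $p$ large, multiply by $\rho^{p\eta}$ and sum over the grid and the scales.

Next, string together loops around $A_{\rho',2\rho'}(z)$ and crossings of $A_{\rho'/2,4\rho'}(z)$ for $\rho'=2^{-k}\rho$. For $\tD$, stop at scale $\ep$ and finish with a segment. For $D$, use lower semicontinuity. This gives a path from $z$ to $\partial B_{4\rho}(z)$ and a loop around $A_{\rho,2\rho}(z)$, of total length at most $C\Lambda_\rho W_\rho(z)$.

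In (b), the path for $v$ meets the loop for $u$. In (c) we may assume $|u-v|>4\rho$, by (b). Then every path from $\ol{B_\rho(u)}$ to $\ol{B_\rho(v)}$ meets both loops, which gives both claims.
\end{proof}

\subsection{Loops on which the field is thin}

\begin{lem}\label{lem-cheap}
Almost surely, for all $R,r_0,T,\eta>0$ there is $\rho>0$ with the following property. If $z\in B_R$ and $D(z,\partial B_{r_0}(z))\le T$, then $D(\aro A_{\rho',2\rho'}(z))<\eta$ for some $\rho'\in[\rho,r_0/2]$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem-good}, the number of good scales in $[\rho,r_0/2]$ tends to infinity uniformly in $z$ as $\rho\to0$. The distances across the corresponding annuli sum to at most $T$.
\end{proof}

\begin{lem}\label{lem-thin}
There is a simple loop $\pi$ around $A_{1/2,4}$ with $\len(\pi;D)\le D(\aro A_{1,3})$ and $\PP[\sup_\pi W_1>\tau^{-\beta}]=O(\tau^{10^5})$ as $\tau\to0$.
\end{lem}
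\begin{proof}
Let $\lambda=4D(\aro A_{1,3})$. Among loops in $\ol{A_{1/2,4}}$ with non-zero winding number about $0$, minimize $\len(\pi)+\lambda\max_\pi\operatorname{dist}(\cdot,A_{1,3})$. A minimizer exists by (F2), the Arzel\`a--Ascoli theorem and lower semicontinuity. It is simple, has length at most $\lambda/4$, and stays within distance $1/4$ of $A_{1,3}$.

Let $z\in\pi$, let $\rho\le1/20$, and let $\pi'$ be a simple loop around $A_{\rho,2\rho}(z)$. Some excursion of $\pi$ outside $\pi'$, closed up by an arc of $\pi'$, has non-zero winding number. By minimality,
\[
\len(\pi\cap B_\rho(z))\le D(\aro A_{\rho,2\rho}(z))+2\lambda\rho .
\]
So~\eqref{eqn-fill} applies to $m(\rho):=\len(\pi\cap B_\rho(z))+2\lambda\rho$, which is at most $\lambda$ for $\rho\le1/10$. By Lemma~\ref{lem-good} with $N=10^6$, there is a random $\rho_*$ with $\PP[\rho_*<\tau]=O(\tau^{10^6})$ such that $m(\rho)\le C\lambda\rho^{2\beta}$ for all $\rho\le\rho_*$ and $z\in\pi$. Lemma~\ref{lem-basic}(a) gives $w_\rho(z)\le\Lambda\rho^{-\beta}m(2\rho)$ for $\rho\le1/20$. Hence $\sup_\pi W_1\le C\Lambda^C\lambda\rho_*^{-2\beta}$, and the tail bound follows.
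\end{proof}

Applying this at all rational centers and scales, we see that a.s.\ every point is surrounded by arbitrarily small loops on which $W_1$ is bounded. We call these \emph{thin loops}. Around a non-singular point they can also be taken arbitrarily short, by Lemma~\ref{lem-cheap}.

Let $s$ be small and $\ep\le s^{10}$. We write $a\lesssim b$ if $a\le s^{-o(1)}b$, for a deterministic $o(1)$ as $s\to0$ which is uniform in $\ep$ and $\kappa$. A point $z$ is \emph{$\ell$-thin} if $W_\ell(z)\lesssim s^{-\beta/100}w_\ell(z)$.

\begin{lem}\label{lem-reg}
There is an event $\mcl R_s$ of probability $1-O(s^{101})$ on which~\eqref{eqn-trunc} and the following hold.
\begin{itemize}
\item[(R1)] Lemma~\ref{lem-basic} holds with $R=10$ and $\Lambda_\rho\lesssim1$ for $\rho\ge s^6$.
\item[(R2)] For $\ell\in\{s^{7/2},s^{33/8}\}$, each path in $B_2$ of diameter at least $\ell$ contains an $\ell$-thin point.
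\item[(R3)] Let $\rho_1<\rho_2$ belong to $\{s^{k/8}:1\le k\le40\}$. If $z\in B_2$ lies on a $D$- or $\tD$-geodesic with endpoints outside $B_{2\rho_2}(z)$, then $w_{\rho_1}(z)\lesssim s^{\beta/8}w_{\rho_2}(z)$.
\end{itemize}
\end{lem}
\begin{proof}
For (R1), let $\eta\to0$ slowly with $s$. For (R2), apply Lemma~\ref{lem-thin} with $\tau=s^{1/100}$, at scale $\ell/10$, around each point of a grid of mesh $\ell/100$. For (R3), let $m(\rho)$ be the time the geodesic spends in $B_\rho(z)$. For $\rho\le\rho_2$ it is at most the distance around $A_{\rho,2\rho}(z)$, while $m(2\rho)-m(\rho)$ is at least the distance across. Apply~\eqref{eqn-fill} with $N=10^6$, then (R1).
\end{proof}

We will cut geodesics as follows. Split a geodesic in $B_2$ of length $T$ into arcs at successive exits from balls of radius $\ell$, each centered at the previous exit point. Choose an $\ell$-thin point $u_i$ on each complete arc. That arc has length $\gtrsim w_\ell(u_i)$. So on $\mcl R_s$, the points $u_i$ cut the geodesic into pieces of diameter at most $4\ell$, and
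\begin{equation}\label{eqn-cut}
\sum_iW_{s^{1/8}\ell}(u_i)\le s^{\beta/10}T .
\end{equation}

\section{Polynomial decay of the error}\label{sec-error}

\subsection{Statement and setup}

For an ordering $(d,d')$ of the two metrics $D,\tD$, consider the inequality
\begin{equation}\label{eqn-compare}
d'(u,v)\le(1+x)d(u,v)+x\big(W_{s\vee\ep}(u)+W_{s\vee\ep}(v)\big),
\end{equation}
which is void if one of the weights is infinite. Call $u,v\in B_{1/4}$ a \emph{short pair} if $d(u,v)<d(\acr A_{1/4,1/2})$ for both metrics. This condition does not depend on $\kappa$, and it confines both geodesics to $B_{1/2}$.

\begin{defn}
Let $X(\ep,s,\kappa)$ be the least $x\ge0$ such that, with probability at least $1-s^{100}$, \eqref{eqn-compare} holds for both orderings and all $u,v$ joined by a $d$-geodesic contained in $B_1$. Define $X^-(\ep,s,\kappa)\le X(\ep,s,\kappa)$ in the same way, using only short pairs.
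\end{defn}

\begin{prop}\label{prop-main}
There are $\kappa_*,\alpha\in(0,\infty)$ such that $\kappa(\ep)\to\kappa_*$ and, for each small $\ep$, there is $s\le\ep^\alpha$ with $X(\ep,s,\kappa_*)\le\ep^\alpha$.
\end{prop}

We deduce this from the next two propositions. In both, $s$ is smaller than a constant, $\ep\le s^{10}$, and $(\ep,\kappa)$ is admissible. Put $\gamma:=\beta/200$.

\begin{prop}\label{prop-scale}
We have
\[
X(\ep,s,\kappa)\le(1+s^{10\gamma})X^-(\ep/s^4,s^{1/4},\kappa)+s^{10\gamma}X(\ep/s^4,s^4,\kappa)+4\ep .
\]
\end{prop}

\begin{prop}\label{prop-contract}
There are $c_*,x_0\in(0,1/100)$, not depending on $s$, with the following property. If $X(\ep,s^4,\kappa)\le x$ and $\ep^{1/2}\le x\le x_0$, then there is $\kappa'$ with $|\log(\kappa'/\kappa)|\le x$ and
\[
X^-(\ep,s,\kappa')\le(1-c_*)x .
\]
\end{prop}

Directly from the definition,
\begin{equation}\label{eqn-recenter}
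1+X(\ep,s,\kappa')\le e^{|\log(\kappa'/\kappa)|}\big(1+X(\ep,s,\kappa)\big).
\end{equation}
We also need the following a priori bounds.

\begin{lem}\label{lem-apriori}
\begin{itemize}
\item[(a)] For each $\eta>0$ and admissible $(\ep,\kappa)$, $X(\ep,s,\kappa)\le C_\eta(\ep s)^{-\eta}$.
\item[(b)] For fixed $s$, $X(\ep,s,\kappa(\ep))\to0$ as $\ep\to0$.
\item[(c)] If $s,\ep$ are small and $X(\ep,s,\kappa),X(\ep,s,\kappa')\le x\le1/100$, then $|\log(\kappa'/\kappa)|\le5x$.
\end{itemize}
\end{lem}
\begin{proof}
(a) Along a $d$-geodesic, mark successive exit points $z_i$ from balls of radius $\ep/2$. Each step has length at least $w_\ep(z_i)/(C\Lambda_\ep^C)$. String together $d'$-loops around $A_{\ep,2\ep}(z_i)$ and $d'$-crossings of $A_{\ep/2,4\ep}(z_i)$, and attach $u,v$ as in the proof of Lemma~\ref{lem-basic}. This gives~\eqref{eqn-compare} with $x=C\Lambda_\ep^C$. Now use the moments of $\Lambda$.

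(b) Fix a small $\rho$. For $u,v\in B_1$, choose $u',v'\in\rho\ZZ^2$ within distance $\rho$ of them, and put $d_j=d(\ol{B_{j\rho}(u')},\ol{B_{j\rho}(v')})$. By Lemma~\ref{lem-basic}(c), for both metrics and $j=1,2$,
\[
d_j\le d(u,v)\le d_j+C\Lambda\rho^{\beta/2}s^{-\beta}(W_s(u)+W_s(v)).
\]
By (F1), $\tD_1\ge D_1-o(1)$ and $\tD_2\le D_1+o(1)$ in probability, for each of the finitely many pairs $u',v'$. Since $\inf_{B_1}W_s>0$, the claim follows by letting $\ep\to0$ and then $\rho\to0$.

(c) Fix $v\ne0$ close to $0$. By Lemma~\ref{lem-basic}(b) and (F4), $(0,v)$ is a short pair with probability at least $3/4$ for all small $\ep$. For small $s,\ep$, also $W_{s\vee\ep}(0)+W_{s\vee\ep}(v)\le D(0,v)$ with probability at least $3/4$. So with positive probability, $\tD(0,v)/D(0,v)\in[\frac{1-x}{1+x},1+2x]$ for both normalizations.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-main} assuming the one-step estimates}

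We choose $s$ small and then an integer $n_0$ large. Fix $\ep_0\in(s^4,1]$; all estimates below are uniform in $\ep_0$. Put
\[
\ep_m:=\ep_0s^{4m},\qquad s_j:=s^{4^j},\qquad\delta_m:=x_0(1-c_*/2)^{m-n_0}.
\]
Then $\delta_0$ is as large as we wish, $\delta_m\ge2^{-m}\delta_0$, and $4\ep_m\le s\delta_m$ for $m\ge1$. We construct $\kappa_m$ for $m\ge1$ by induction, so that
\begin{itemize}
\item[(I1)] $(\ep_m,\kappa_m)$ is admissible, and $|\log(\kappa_m/\kappa_{m-1})|\le\min\{\delta_{m-1},\frac\gamma4\log s^{-1}\}$ if $m\ge2$;
\item[(I2)] $X(\ep_m,s,\kappa_m)\le\delta_m$;
\item[(I3)] $X(\ep_m,s_j,\kappa_m)\le s_j^{-\gamma}\delta_m$ for all $j\ge0$.
\end{itemize}

\step{Step 1: choice of $\kappa_m$.}
For $m\le n_0$, take $\kappa_m=\kappa(\ep_m)$. The quantities $|\log(\kappa(\ep_m)/\kappa(\ep_{m-1}))|$ and $X(\ep_m,s,\kappa(\ep_m))$ are bounded and tend to zero. Together with~\eqref{eqn-potter}, this gives (I1) and (I2) for all $m\le n_0$, if $n_0$ is large.

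For $m>n_0$, Proposition~\ref{prop-contract} with $s^{1/4}$ in place of $s$ gives $\kappa_m$ with $|\log(\kappa_m/\kappa_{m-1})|\le\delta_{m-1}$ and
\begin{equation}\label{eqn-gain}
X^-(\ep_{m-1},s^{1/4},\kappa_m)\le(1-c_*)\delta_{m-1}.
\end{equation}
By Lemma~\ref{lem-apriori}(b) and (c), $|\log(\kappa_{m-1}/\kappa(\ep_{m-1}))|\le5x_0$. So (I1) holds.

\step{Step 2: proof of (I2).}
For $k=4^j<m$ and $i\ge0$, the induction hypothesis and~\eqref{eqn-recenter} give
\begin{equation}\label{eqn-past}
X(\ep_{m-k},s_i,\kappa_m)\le s_j^{-\gamma/4}(s_i^{-\gamma}+k)\delta_{m-k}\le s_j^{-\gamma/2}s_i^{-\gamma}\delta_m .
\end{equation}
For $m>n_0$, Proposition~\ref{prop-scale}, \eqref{eqn-gain} and~\eqref{eqn-past} yield
\[
X(\ep_m,s,\kappa_m)\le(1+s^{10\gamma})(1-c_*)\delta_{m-1}+(s^{5\gamma}+s)\delta_m\le\delta_m .
\]
The last step uses that $c_*$ does not depend on $s$.

\step{Step 3: proof of (I3).}
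The case $j=0$ follows from (I2), so let $j\ge1$. If $4^j>m/3$, then $\ep_m\ge s_j^{16}$ and $\delta_m\ge\delta_0s_j^{\gamma/2}$, so Lemma~\ref{lem-apriori}(a) suffices. Otherwise $\ep_m\le s_j^{10}$, and Proposition~\ref{prop-scale} and~\eqref{eqn-past} give
\[
X(\ep_m,s_j,\kappa_m)\le(2s_j^{-3\gamma/4}+s_j^{5\gamma}+s)\delta_m\le s_j^{-\gamma}\delta_m .
\]

\step{Step 4: conclusion.}
By (I1), $\kappa_m$ has a limit $\kappa_*\in(0,\infty)$, and $|\log(\kappa_m/\kappa_*)|\le C\delta_m$. By (I2) and Lemma~\ref{lem-apriori}(b) and (c), $\kappa(\ep_m)/\kappa_m\to1$ uniformly in $\ep_0$. Since $\kappa(\ep_0s^{4m})/\kappa(s^{4m})\to1$, the limit $\kappa_*$ does not depend on $\ep_0$. Every small $\ep$ is of the form $\ep_m$, so $\kappa(\ep)\to\kappa_*$.

Finally, take the largest $j$ with $s_j^{-\gamma}\le\delta_m^{-1/2}$. By (I3) and~\eqref{eqn-recenter}, both $s_j$ and $X(\ep_m,s_j,\kappa_*)$ are exponentially small in $m$. \qed

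\subsection{Proof of Proposition~\ref{prop-scale}}

Put $\sigma=s^2$, $r=s^4$, $\ell=s^{33/8}$, $x=X^-(\ep/r,s^{1/4},\kappa)$ and $x'=X(\ep/r,s^4,\kappa)$. We use the $O(s^{-8})$ balls $B_r(z)$ with $z\in(r/10)\ZZ^2\cap B_2$.

\step{Step 1: there are few bad balls.}
By~\eqref{eqn-scale}, with probability $1-O(s^{392})$ the rescaled event defining $x'$ holds in all of these balls.

Call $B_r(z)$ \emph{bad} if there are $u,v\in B_{r/4}(z)$ with the following two properties, where distances are the internal distances of $D$ and $\wh D$ in $B_{r/2}(z)$. For both metrics, the distance from $u$ to $v$ is less than half the distance across $A_{r/4,r/2}(z)$. Moreover, \eqref{eqn-compare} fails for some ordering, with constant $x+\ep(1+x)$ and weight $W_{rs^{1/4}}$.

This event is local to $B_r(z)$. By~\eqref{eqn-trunc} and the definition of $x$, it has probability at most $2s^{25}$. By Lemma~\ref{lem-holder}, the probability that there are $25$ disjoint bad balls is $O((s^{-8}s^{25/2})^{25})$. So with probability at least $1-s^{100}$, the event $\mcl R_s$ occurs, the bound $x'$ holds in every ball, and the bad balls are covered by $24$ balls of radius $3r$. We work on this event.

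\step{Step 2: cutting a geodesic.}
Let $P\subset B_1$ be a $d$-geodesic from $u$ to $v$ of length $T$, and put $\sW=W_s(u)+W_s(v)$. Cut $P$ at $\ell$-thin points as in~\eqref{eqn-cut}. Assign to each piece a ball whose center is within $r/10$ of its starting point. Call a piece \emph{exceptional} if it meets $B_{3\sigma}(u)\cup B_{3\sigma}(v)$ or if its ball is bad.

By Lemma~\ref{lem-basic}(c), pieces of the first kind have total length $\lesssim s^\beta\sW$. The other exceptional pieces lie in at most $24$ balls $B_{6r}(y)$, with $y\in P$ at distance at least $3\sigma$ from $u$ and $v$. By (R1) and (R3), the time $P$ spends in such a ball is
\[
\lesssim w_r(y)\lesssim s^{\beta/8}w_\sigma(y)\lesssim s^{\beta/8}T .
\]
So the exceptional pieces have total length at most $s^{\beta/10}(T+\sW)$.

Let $y,y'$ be the ends of a piece which is not exceptional. By Lemma~\ref{lem-basic}(b), thinness and (R3), both $D(y,y')$ and $\tD(y,y')$ are $\lesssim s^{-\beta/100}w_\ell(y)\lesssim s^{\beta/10}w_r(y)$. By (R1), $y,y'$ therefore have the first property in the definition of a bad ball. Hence they satisfy~\eqref{eqn-compare} with constant $x_1:=x+3\ep(1+x)$ and weight $W_{rs^{1/4}}=W_{s^{1/8}\ell}$.

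\step{Step 3: summation.}
Use $x'$ on the exceptional pieces and $x_1$ on the others. By the triangle inequality and~\eqref{eqn-cut},
\[
d'(u,v)\le(1+x_1)T+C(x_1+x')s^{\beta/10}(T+\sW).
\]
This proves the proposition, since $10\gamma=\beta/20$. \qed

\section{Gates}\label{sec-gates}

This section concerns only the LQG metric. All lengths are $D$-lengths.

\subsection{Stability of geodesics}

\begin{lem}\label{lem-stable}
Almost surely, the following is true. Let $P:[0,L]\to\mathbb C$ be the geodesic between rational points $o,o'$, let $0<t_1<t<t_2<L$, and put $a=P(t)$. If $u_n\to P(t_1)$ and $v_n\to P(t_2)$ are non-singular, then $D(u_n,v_n)=D(u_n,a)+D(a,v_n)$ for large $n$.
\end{lem}
\begin{proof}
\textit{Step 1: geodesics from $u_n$ to $v_n$ eventually lie in any neighborhood of $P([t_1,t_2])$.}
In this step $t_1=0$ is allowed. The sets
\[
S_\eta:=\{y:D(P(t_1),y)+D(y,P(t_2))\le t_2-t_1+\eta\}
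\]
are compact. By uniqueness of $P$, they decrease to $P([t_1,t_2])$ as $\eta\downarrow0$. Surround $P(t_1)$ and $P(t_2)$ by small, short loops. These meet $P$, so all their points are $D$-close to $P(t_1)$ and $P(t_2)$ respectively. For large $n$, each point of the geodesic which is not surrounded by one of the loops lies on a sub-geodesic from one loop to the other. It therefore lies in $S_\eta$, with $\eta$ as small as we like.

\step{Step 2: if $t<\tau<L$ and $q_n\to P(\tau)$ are rational, the geodesic $P_n$ from $o$ to $q_n$ eventually agrees with $P$ on $[0,t]$.}
Fix $\tau_0\in(t,\tau)$ and a disk containing $\mcl B_{\tau_0}^\bullet(o)$. Join $o'$ to the exterior of this disk by a path $\Gamma$ which avoids the simple arc $P([0,\tau])$. From a fixed countable family, choose a bump function $f\ge0$ which vanishes near $P([0,\tau])$ and is so large near $\Gamma$ that $D_{h+f}(o,\Gamma)>\tau_0$.

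The filled $D_{h+f}$-ball of radius $\tau_0$ then misses a neighborhood of $P(\tau)$. By Step 1, $P_n$ is a $D_{h+f}$-geodesic for large $n$. By absolute continuity (F3) holds for $h+f$, so $P_n|_{[0,t]}$ takes finitely many values. A value taken infinitely often is contained in $P$ by Step 1, so it equals $P|_{[0,t]}$.

\step{Step 3: planarity.}
Apply a homeomorphism of the plane which sends $P(\tau)$ to the real number $\tau$ for each $\tau$. By Step 2, there are rational points $q'_+$ above and $q'_-$ below the axis, close to $P(\frac{t+t_2}2)$, whose geodesics to $o$ contain $P([0,t])$. Apply Step 2 to these two geodesics, started from $q'_\pm$. This gives rational points $q_+$ above and $q_-$ below the axis, close to $P(\frac{t_1+t}2)$, such that all four geodesics from $\{q_+,q_-\}$ to $\{q'_+,q'_-\}$ pass through $a$.

Let $Y$ be the union of the geodesics from $a$ to $q_\pm$, and define $Y'$ likewise with $q'_\pm$. Then $D(y,y')=D(y,a)+D(a,y')$ for $y\in Y$ and $y'\in Y'$. By Step 1, we can arrange that $Y$ and $Y'$ lie in the strip $\{t_1<\operatorname{Re}z<t_2\}$. Each is connected and has points on both sides of the axis. By Step 1 again, for large $n$ a geodesic from $u_n$ to $v_n$ meets both sets. It can therefore be rerouted through $a$ at no cost.
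\end{proof}

\subsection{Definition and existence of gates}

The definition involves deterministic constants $c_g,C_g>0$ and open balls $U_\pm\subset B_{1/4}$. Put $\omega:=c_gw_{1/2}(0)$.

\begin{defn}
The \emph{gate event} $\mcl G$ is the event that there are simple loops $\pi_\pm,\wh\pi_\pm\subset B_{1/4}$ as follows. The loop $\pi_\pm$ surrounds the concentric double of $U_\pm$, the loop $\wh\pi_\pm$ surrounds $\pi_\pm$, the closed regions bounded by $\wh\pi_-$ and $\wh\pi_+$ are disjoint, and:
\begin{itemize}
\item[(G1)] $D(\acr A_{1/4,1/2})\ge100\omega$. The bound $W_{1/4}\le C_g\omega$ holds on the four loops, and at some point of each crossing of $A_{1/2,3/4}$.
\item[(G2)] Each set $\pi_\pm\cup\wh\pi_\pm$ has $D$-diameter at most $\omega/100$, and $\omega\le D\le3\omega$ on $\pi_-\times\pi_+$.
\item[(G3)] Let $u,u'\in\pi_-$, $v,v'\in\pi_+$, $p\in\wh\pi_-$ and $q\in\wh\pi_+$. If $D(u,y)+D(y,v)\le D(u,v)+\omega/C_g$ for both $y=p$ and $y=q$, then
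\begin{equation}\label{eqn-merge}
D(u',v')-D(u,v)=D(u',p)-D(u,p)+D(q,v')-D(q,v).
\end{equation}
\end{itemize}
\end{defn}

By (G1) and (G2), $\mcl G$ is local to $B_1$. To lead paths into a gate we need a second event. It involves $b>1$ and two connected open sets $V_\pm\supset\pm[4b,6b]$. We require that $\ol{V_-},\ol{V_+},\ol{B_1}$ are disjoint, and that $V_\pm\setminus B_{3b}$ lies within distance $b/2$ of $\pm[3b,6b]$. Let $\mcl A$ be the following event, which is local to $B_{5b}$: the distance $g:=D(V_-,V_+;B_{3b})$ is finite, and for some $\eta>0$, every path in $B_{5b}$ from $\ol{V_-}$ to $\ol{V_+}$ of length at most $g+\eta$ hits both $U_-$ and $U_+$.

\begin{lem}
The deterministic data can be chosen so that $p_0:=\PP[\mcl G\cap\mcl A]>0$.
\end{lem}
\begin{proof}
By countability and~\eqref{eqn-scale}, it suffices to show that a.s.\ the events hold for $h(y+\ell\,\cdot)$, for some rational $y,\ell$ and some data from a countable family.

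Let $P:[0,L]\to\mathbb C$ be the geodesic from $0$ to $1$, let $z=P(L/2)$, and take a rational $b'$ with $P\subset B_{b'}(z)$. Extend $P$ to a simple arc from $z-6b'$ to $z+6b'$ which is horizontal outside $B_{2b'}(z)$. Remove $P((t',t''))$, where $t'<L/2<t''$. Let $\Gamma_\pm$ be the two remaining arcs, enlarged by the closed $b'/10$-neighborhoods of $z\pm[4b',6b']$. If $t''-t'$ is small, a path from $\Gamma_-$ to $\Gamma_+$ of length at most $t''-t'$ has small diameter. Its ends are then near $z$, hence on $P$, so the path is $P|_{[t',t'']}$.

Choose $y,\ell$ with $z\in B_{\ell/8}(y)$ and $\ol{B_\ell(y)}$ small and disjoint from $\Gamma_\pm$. Put $b=b'/\ell$. Choose $t_-<L/2<t_+$ so that $P([t_-,t_+])\subset B_{\ell/4}(y)$ and $100(t_+-t_-)\le D(\acr A_{\ell/4,\ell/2}(y))$. Choose $c_g$ so that $2\omega$ is very close to $t_+-t_-$. Let $\wh\pi_\pm$ be small, short, thin loops around $P(t_\pm)$, and let $\pi_\pm$ be much smaller and shorter ones. Then (G2) holds. So does (G1) for large $C_g$, since finitely many small thin loops block all crossings of the annulus.

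Suppose that (G3) fails along a sequence in which $\pi_\pm$ shrink to $P(t_\pm)$ and $C_g\to\infty$. By lower semicontinuity and uniqueness of $P$, along a subsequence $p$ and $q$ converge to points of $P((t_-,t_+))$. Apply Lemma~\ref{lem-stable} with $a$ just after $P(t_-)$, and then with $a$ just before $P(t_+)$. Eventually,
\[
D(u',v')-D(u,v')=D(u',p)-D(u,p),\qquad D(u,v')-D(u,v)=D(q,v')-D(q,v).
\]
These add up to~\eqref{eqn-merge}, a contradiction.

Finally, let $U_\pm$ correspond to small rational balls containing $P(t_\pm)$. Let $V_\pm$ correspond to thin neighborhoods of $\Gamma_\pm$ which are finite unions of rational balls. As these neighborhoods and $\eta$ shrink, the paths in the definition of $\mcl A$ converge to $P|_{[t',t'']}$, by the Arzel\`a--Ascoli theorem and lower semicontinuity. So $\mcl A$ holds.
\end{proof}

\subsection{Penalized paths}

Let $E\subset\mcl G$ be any event local to $B_1$ with $\PP[E\cap\mcl A]\ge p_0/2$. No constant below depends on $E$. Given a mesh $\ell$, the gate at $y\in\ell\ZZ^2$ is \emph{open} if $E$ holds for $h(y+\ell\,\cdot)$. Its \emph{weight} is $\omega_y:=c_gw_{\ell/2}(y)$. A path \emph{uses} this gate if it hits both sets $y+\ell U_\pm$. Let $\Phi(P)$ be the total weight of the open gates used by $P$. The rest of this section proves the following.

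\begin{prop}\label{prop-gates}
There are $c_0,\pen\in(0,1)$ with the following property. Let $\ell=s^3$ and $\sigma=s^2$. With probability $1-O(s^{101})$, for all $z_\pm\in\sigma\ZZ^2\cap B_1$ with $|z_+-z_-|\ge10\sigma$, every path $P$ between the balls $K_\pm:=\ol{B_{2\sigma}(z_\pm)}$ satisfies
\[
\len(P)+\pen\,\Phi(P)\ge(1+c_0)D(K_-,K_+).
\]
\end{prop}

For closed balls $K_\pm$ at distance greater than $\ell$ and $\pen\in(0,1)$, let $L=D(K_-,K_+)$. Let $\mcl L$ be the minimum of $\len+\pen\Phi$ over paths from $K_-$ to $K_+$. It is attained, since $\Phi$ is lower semicontinuous under uniform convergence. We call the optimal paths \emph{minimizers}.

By (G1), a path of diameter greater than $\ell$ which hits $y+\ell U_\pm$, for an open gate $y$, has length at least $\omega_y$ in $B_{\ell/2}(y)$. These balls are disjoint. This gives $L\le\mcl L\le2L$ and the following surgery rules.
\begin{itemize}
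\item[(S1)] Let $\pi$ be a loop of diameter greater than $\ell$. The time between the first and last visits of a minimizer to $\pi$ is at most $2\len(\pi)$. If $\pi$ meets $K_-$, the time of the last visit is at most $2\len(\pi)$. Indeed, rerouting along $\pi$ raises $\Phi$ by at most $\len(\pi)$.
\item[(S2)] Let $\ell\le1$ and $K_\pm\cap B_{50}=\emptyset$. Consider two fields, indexed by $1$ and $2$, which agree outside $B_{10}$. Put $T:=2D(\aro A_{20,30})$. Rerouting around this annulus gives $|L_1-L_2|\le T$ and $|\mcl L_1-\mcl L_2|\le T$.
\item[(S3)] In the same setting, let $P$ be a minimizer for the first field. Let $P'$ be obtained by replacing sub-paths of $P$ with paths in $B_{10}$, and suppose $\len_2(P')\le\len_1(P)+\delta$. Then
\[
\mcl L_2\le\mcl L_1+(1+\pen)\delta+\pen T .
\]
Indeed, only gates inside $B_{20}$ can add to $\Phi$, and $\len_2(P'\cap B_{20})\le T+\delta$ by (S1).
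\end{itemize}
The events and ratios considered below are unchanged when a constant is added to the field. We therefore view $h$ modulo additive constant when we resample it.

\subsection{Forcing a minimizer through a gate}

\begin{lem}\label{lem-force}
For each $p>0$ there are an integer $n$, a constant $\Lambda_1$, finitely many disjoint balls $O_k\subset B_5$, and $f\in C_c^\infty(B_5)$ with the following property. Take $\ell=1/n$, put $w=w_{40}(0)$, and obtain $h'$ from $h$ by resampling in $\bigcup_kO_k$. There is an event $\mcl S$, determined by $(h,h')|_{B_{50}}$ modulo a common constant, such that $\PP\big[\PP[\mcl S\,|\,h]<1/\Lambda_1\big]\le p$, and on $\mcl S$:
\begin{itemize}
\item[(i)] $D(\aro A_{20,30})\le\Lambda_1w$, $D(\acr A_{1,2})\ge w/\Lambda_1$, and $|(h',f)_\nabla|\le\Lambda_1$.
\item[(ii)] Suppose $\pen\le1/\Lambda_1$, $K_\pm\cap B_{50}=\emptyset$, and some minimizer for $h$ hits $B_1$. Then every minimizer for $h'':=h'-f$ uses an open gate in $B_5$ of weight at least $w/\Lambda_1$.
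\end{itemize}
\end{lem}
\begin{proof}
We build a ring of very cheap pieces, with a gate in each gap. Let $a=D(\acr A_{1,2})$, and let $T$ be as in (S2).

\step{Step 1: the ring.}
By Lemma~\ref{lem-cheap}, there is a deterministic $\rho<1/4$ such that the following holds with probability at least $1-p/4$. Whenever $z\in B_5$ and $D(z,\partial B_{1/2}(z))\le T+a$, some loop in $B_{1/2}(z)$ of length at most $a/10$ surrounds $B_\rho(z)$.

Fix rational points $z_1,\dots,z_N$ in cyclic order close to $\partial B_3$, with spacing less than $\rho/10$. Let $n$ be a large multiple of their denominators. Put $\lambda=b/n$ and $O_k=B_{10\lambda}(z_k)$. If $n$ is large, then with probability at least $1-p/4$ there are loops $\pi_k$ around $A_{10\lambda,20\lambda}(z_k)$ of total length at most $a/10$.

Join one of the sets $z_k+V_\pm/n$ to one of the sets $z_{k+1}+V_\pm/n$ by a thin tube, using each set once and avoiding the balls $B_{5\lambda}(z_j)$. This produces connected open \emph{pieces} $C_1,\dots,C_N\subset A_{2,4}$ with disjoint closures. We arrange that
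\[
C_k^+:=\ol{C_k\cup B_{20\lambda}(z_k)\cup B_{20\lambda}(z_{k+1})}
\]
has diameter less than $\rho$ and misses the other closed balls of radius $20\lambda$. We also arrange that $\bigcup_k(\ol{C_k}\cup\pi_k)$ separates $B_2$ from $\infty$. Fix rational points $o_k\in C_k$, and $r_0<\lambda$ smaller than all distances between pieces.

Let $\chi$ be a bump function with values in $[0,1]$, equal to $1$ on $\bigcup_kB_{3\lambda}(z_k)$ and supported in $\bigcup_kB_{4\lambda}(z_k)$. Let $\varphi\ge0$ be smooth, and positive exactly on $\bigcup_kC_k$. Put $f=M_1\chi+M\varphi$, $D^1=D_{h'-M_1\chi}$ and $D''=D_{h''}$.

Let $\mcl S_0$ be the event that the two events above occur, and that $E\cap\mcl A$ holds for $h'(z_k+\cdot/n)$ for every $k$. On $\mcl S_0$ the gates at the $z_k$ are open for $h''$, because $f$ is constant on each $B_{1/n}(z_k)$. We now show that on $\mcl S_0$, in the setting of (ii), every minimizer for $h''$ uses one of them, provided $M_1$ is large and then $M$ and $1/\pen$ are large.

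\step{Step 2: the pieces are cheap.}
Given $T',\eta>0$, the following holds for large $M$.
\begin{itemize}
\item[$(*)$] Any path from a point $z\in\ol{C_k}$ to $\partial B_{r_0}(z)$, of $D^1$-length at most $T'$, is at $D''(\cdot,\cdot;B_{10})$-distance less than $\eta$ from $o_k$.
\end{itemize}
Indeed, Lemma~\ref{lem-cheap} gives a loop in $B_{r_0}(z)$ of $D^1$-length less than $\eta/2$ which surrounds $B_{\rho'}(z)$, with $\rho'$ independent of $z$. Join a finite $\rho'/2$-dense set of rational points of $C_k$ to $o_k$ by paths in $C_k$ of finite length; these exist by the construction in Lemma~\ref{lem-basic}. The loop meets both this network and the given path. The $D''$-length of the network tends to zero as $M\to\infty$.

\step{Step 3: the minimum decreases.}
Take a minimizer for $h$ which hits $B_1$. Between its first and last visits to $\bigcup_k(\ol{C_k}\cup\pi_k)$ it has length at least $2a$. The two remaining portions are not affected by the change of field. By $(*)$, they can be joined through the points $o_k$ and the loops $\pi_k$, at $D''$-cost at most $a/10+(2N+2)\eta$. So for small $\eta$ and $\pen$, (S3) gives $\mcl L''\le\mcl L-a$.

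\step{Step 4: a minimizer $P''$ for $h''$ meets at least two of the sets $\ol{C_k}$.}
Suppose it meets none except possibly $\ol{C_j}$. Delete the part between its first and last visits to $C_j^+$, if there are any. Reroute what remains along the loops $\pi_k$, so that it avoids all the balls $O_k$. Then join the two portions by a loop around $C_j^+$, given by Step 1. The result has $D$-length at most $\len(P'';D'')+3a/10$. For small $\pen$, (S3) gives $\mcl L<\mcl L''+a$, contrary to Step 3.

\step{Step 5: crossing a gap.}
Let $\Gamma$ be a sub-path of $P''$ from $\ol{C_i}$ to $\ol{C_j}$, with $i\ne j$, which meets no piece in between. Apply $(*)$ just before the first visit to $\ol{C_i}$ and just after the last visit to $\ol{C_j}$. Then (S3), with both fields equal to $h''$, gives
\begin{equation}\label{eqn-gap}
\len(\Gamma;D^1)\le D''(o_i,o_j;B_{10})+2\eta+\pen T .
\end{equation}
Let $g_k$ be the $D_{h'}$-distance within $B_{3\lambda}(z_k)$ between the two sets $z_k+V_\pm/n$. By $(*)$,
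\begin{equation}\label{eqn-gap2}
D''(o_{k-1},o_k;B_{10})\le e^{-\xi M_1}g_k+3\eta .
\end{equation}
Let $\mu>0$ be the infimal $D_{h'}$-length of a path in $B_{10}$ of diameter at least $r_0/2$. Choose $M_1$ so that $e^{-\xi M_1}\sum_kg_k<\mu/2$. For small $\eta$ and $\pen$ we get $\len(\Gamma;D^1)<\mu$.

Hence $\Gamma$ meets some $B_{4\lambda}(z_k)$ and stays in $B_{5\lambda}(z_k)$. So it joins the closures of the two sets $z_k+V_\pm/n$, and $\{i,j\}=\{k-1,k\}$. Now~\eqref{eqn-gap} and~\eqref{eqn-gap2} give
\[
\len(\Gamma;D_{h'})\le g_k+e^{\xi M_1}(5\eta+\pen T).
\]
By $\mcl A$, for small $\eta$ and $\pen$ the path $\Gamma$ uses the gate at $z_k$.

\step{Step 6: choice of constants.}
The resampled fields in the balls $O_k$ are conditionally independent given $h$. By Lemma~\ref{lem-cond}, there is $c>0$ such that $\PP[\mcl S_0\,|\,h]\ge2c$ with probability at least $1-3p/4$.

The thresholds for $M_1$, $M$ and $1/\pen$ found above are finite. They are determined by $(h,h')|_{B_{50}}$ modulo a common constant, and do not depend on $E$ or $K_\pm$. The same is true of the least $\Lambda_1$ for which (i) and the bound on the weights hold. Choose deterministic $M_1,M,\Lambda_1$, in this order, so that the event that $\mcl S_0$ occurs but a threshold is violated has probability at most $cp/4$. Let $\mcl S$ be the rest of $\mcl S_0$. Markov's inequality gives $\PP[\PP[\mcl S\,|\,h]<c]\le p$, and we may take $\Lambda_1\ge1/c$.
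\end{proof}

\subsection{Proof of Proposition~\ref{prop-gates}}\label{sec-count}

Fix $z_\pm$, and put $G=\mcl L/L-1$ and $\Pi(\eta)=\PP[G\le\eta]$. There are $O(s^{-8})$ pairs $z_\pm$, so it suffices to show that $\Pi(c_0)=O(s^{200})$. A local modification of the field barely changes $G$, and we use this to compare $\Pi$ at nearby arguments. We must also rule out that a minimizer spends most of its length where Lemma~\ref{lem-force} does not apply.

\step{Step 1: setup.}
Let $p>0$, to be chosen, and let $n$ be given by Lemma~\ref{lem-force}. Put $r_k=100^kn\ell$ and $w_{z,k}=w_{40r_k}(z)$. Let $F_z$ be the event $\{\PP[\mcl S\,|\,h]<1/\Lambda_1\}$, transported to center $z$ and scale $r_0$. It is local to $B_{50r_0}(z)$ and has probability at most $p$.

Fix a bump function $\psi\ge0$, equal to $1$ on $A_{4,6}$ and supported in $A_{3,7}$. With $w=w_{40}(0)$, let $\mcl N$ be the event that:
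\begin{itemize}
\item the distances across $A_{5,6}$ and $A_{10,20}$ are at least $w/\Lambda_0$;
\item the distances around $A_{4,5}$ and $A_{20,30}$ are less than $\Lambda_0w$;
\item $|(h,\psi)_\nabla|\le\Lambda_0$, and the harmonic extension of $h$ into $B_2$ has oscillation at most $\Lambda_0$ on $B_{3/2}$.
\end{itemize}
This event is local to $A_{1,50}$, and is determined by the field outside $B_2$. Let $\mcl N_{z,k}$ be its copy at center $z$ and scale $r_k$. For $k\ge1$, put $F_{z,k}=F_z\setminus\bigcup_{1\le j<k}\mcl N_{z,j}$, which is local to $B_{r_k}(z)$. By (F5), for large $\Lambda_0$,
\begin{equation}\label{eqn-F}
\PP[F_{z,k}]\le\min\{p,C100^{-6k}\}.
\end{equation}

Let $R$ be a large fixed power of $1/s$. Let $\mcl H$ be the event that:
\begin{itemize}
\item $2D(\aro A_{2,3})<D(\acr A_{R/2,R})$, so that minimizers stay in $B_R$ by (S1);
\item the conclusion of Lemma~\ref{lem-good}, with a large $N$, holds at all points of $B_{2R}$, for $(\rho_1,\rho_2)=(s^{2.2},s^{2.1})$ and $(s^{2.4},s^{2.3})$;
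\item for each $z\in r_0\ZZ^2\cap B_{2R}$, some $\mcl N_{z,k}$ with $k\ge1$ and $r_k\le s^{2.5}$ occurs.
\end{itemize}
By (F4), (F5) and $Q>0$, we can choose $R$, $N$ and $\Lambda_0$, independently of $p$, so that $\PP[\mcl H^c]=O(s^{200})$.

\step{Step 2: the length of a minimizer is spread out.}
Work on $\mcl H$, and let $P$ be a minimizer. Let $z$ be its last point within distance $s^{2.2}$ of $K_-$, and let $m(\rho)$ be the last time it is in $\ol{B_\rho(z)}$. By (S1), \eqref{eqn-fill} applies to $m$. So for some $\nu>0$, $P$ spends time at most $s^\nu L$ within distance $s^{2.2}$ of $K_-$, and likewise for $K_+$.

Let $\mcl Z$ be the set of $z\in r_0\ZZ^2\cap B_{2R}$ at distance at least $s^{2.2}/2$ from $K_-\cup K_+$. For $z\in\mcl Z$, the same argument with $m(\rho)=\len(P\cap B_\rho(z))$ gives $\len(P\cap B_{s^{2.4}}(z))\le s^\nu L$.

Let $H_z$ be the event that $G\le\eta$, and that some minimizer hits $B_{r_0}(z)$ and satisfies this last bound. The balls $B_{r_0}(z)$ with $z\in\mcl Z$ carry length at least $L/2$ of $P$. So by (S1), on $\mcl H\cap\{G\le\eta\}$,
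\begin{equation}\label{eqn-split}
\frac12\le\sum_{z\in\mcl Z}\one_{H_z\setminus F_z}\frac{2\Lambda_1w_{z,0}}L+\sum_{z\in\mcl Z}\ \sum_{k\ge1:\,r_k\le s^{2.5}}\one_{H_z\cap F_{z,k}\cap\mcl N_{z,k}}\frac{2\Lambda_0w_{z,k}}L .
\end{equation}
On the event in any one term, $w_{z,k}\le Cs^\nu L$. So by (S2), any change of the field in $B_{10r_k}(z)$ leaves $G\le\eta':=\eta+s^{\nu/2}$, and at most doubles $L$.

\step{Step 3: the second sum.}
Let $Z_{z,k}$ be $w_{z,k}/L$ times the indicator that $G\le\eta'$ and every minimizer has length at least $w_{z,k}/\Lambda_0$ in $B_{20r_k}(z)$. Counting overlaps,
\[
\sum_zZ_{z,k}\le C100^{2k}\one_{\{G\le\eta'\}} .
\]
Rescale so that $z=0$ and $r_k=1$. Obtain $h'$ by resampling in $B_2$, and put $h''=h'-M\psi$. On $H_z\cap\mcl N_{z,k}$, reroute the minimizer along a short loop around $A_{4,5}$. The new path avoids $B_4$ and still crosses $A_{5,6}$. So (S3) applies with
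\[
\delta=-(1-e^{-\xi M})w/\Lambda_0+e^{-\xi M}\Lambda_0w .
\]
For $M$ large and $\pen$ small, depending only on $\Lambda_0$, we get $\mcl L''<\mcl L$. A path which avoids $B_{10}$ has the same cost for both fields. Hence every minimizer for $h''$ hits $B_{10}$ and crosses $A_{10,20}$. Thus $w_{z,k}/L\le2Z_{z,k}(h'')$.

The fields $h$ and $h'$ are conditionally independent given the field outside $B_2$. So Lemma~\ref{lem-cond} and~\eqref{eqn-cm} give
\[
\EE\Big[\one_{H_z\cap F_{z,k}\cap\mcl N_{z,k}}\frac{w_{z,k}}L\Big]\le C\PP[F_{z,k}]^{1/2}\,\EE\big[\one_{\mcl N_{z,k}}Z_{z,k}(h'-M\psi)\big]\le C\PP[F_{z,k}]^{1/2}\,\EE[Z_{z,k}].
\]
The constants here depend only on $\Lambda_0$. By~\eqref{eqn-F}, we can fix $p$ so small that the second sum in~\eqref{eqn-split} has expectation at most $\Pi(\eta')/8$. This determines $n$ and $\Lambda_1$. We then fix a small enough $\pen\le1/\Lambda_1$.

\step{Step 4: the first sum.}
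Let $Z_z$ be $w_{z,0}/L$ times the indicator that $G\le\eta'$ and every minimizer uses an open gate in $B_{5r_0}(z)$ of weight at least $w_{z,0}/\Lambda_1$. A minimizer satisfies $\pen\Phi(P)\le\mcl L-L=GL$. Hence $\sum_zZ_z\le C\eta'\one_{\{G\le\eta'\}}$. By Lemma~\ref{lem-force} and~\eqref{eqn-cm},
\[
\EE\Big[\one_{H_z\setminus F_z}\frac{w_{z,0}}L\Big]\le\Lambda_1\EE\Big[\one_{H_z\cap\mcl S}\frac{w_{z,0}}L\Big]\le2\Lambda_1\EE\big[\one_{\{|(h',f)_\nabla|\le\Lambda_1\}}Z_z(h'-f)\big]\le C\EE[Z_z].
\]
So the first sum in~\eqref{eqn-split} has expectation at most $C\eta'\Pi(\eta')$.

\step{Step 5: conclusion.}
Take expectations in~\eqref{eqn-split}. If $c_0$ is a small enough constant, then for all $\eta\le2c_0$,
\[
\Pi(\eta)\le\tfrac12\Pi(\eta+s^{\nu/2})+\PP[\mcl H^c].
\]
Iterating $\lfloor c_0s^{-\nu/2}\rfloor$ times from $\eta=c_0$ gives $\Pi(c_0)=O(s^{200})$. \qed

\section{Convergence of LFPP}\label{sec-final}

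\subsection{Proof of Proposition~\ref{prop-contract}}

Put $\ell=s^3$, $\sigma=s^2$ and $\Delta=\tD-D$. At scale $\ell$, let $E_\pm$ be the event that $\mcl G$ holds with loops such that
\[
\pm\big(\wh D(u,v;B_{3\ell/4})-D(u,v)\big)\le0\qquad\text{for some }(u,v)\in\pi_-\times\pi_+ .
\]
These two events are local to $B_\ell$, and their union is $\mcl G$. So one of them can serve as the event $E$ in Proposition~\ref{prop-gates}. Put $(d,d')=(D,\tD)$ if it is $E_+$, and $(d,d')=(\tD,D)$ otherwise. This choice is deterministic.

We work on the intersection of $\mcl R_s$, the event of Proposition~\ref{prop-gates}, and the event that~\eqref{eqn-compare} holds with constant $x$ and weight $W_{s^4}$ for all geodesics in $B_1$. We refer to this last property as \emph{the hypothesis}. The intersection has probability at least $1-s^{100}$.

\step{Step 1: the error across a gate.}
Consider an open gate at $y\in B_{3/4}$, and write $\omega=\omega_y$. For small $s$, we have $W_{s^4}\le\omega/1000$ at all the points named in (G1).

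Let $z,z'$ lie on the four loops. Then $D(z,z')<4\omega$, so the $D$-geodesic between them stays in $B_{\ell/2}(y)$. The hypothesis gives $\tD(z,z')\le5\omega$. Every $\tD$-geodesic from $z$ to $z'$ then stays in $B_{3\ell/4}(y)$. Otherwise the hypothesis, applied to an initial segment ending at a point given by (G1), would contradict $D(\acr A_{\ell/4,\ell/2}(y))\ge100\omega$. So the hypothesis applies in both orders, and
\begin{equation}\label{eqn-local}
|\Delta(z,z')|\le x\big(D(z,z')+\omega/500\big).
\end{equation}

Now let $u,u'\in\pi_-$ and $v,v'\in\pi_+$. On a $\tD$-geodesic from $u$ to $v$, let $p$ be the first point of $\wh\pi_-$ and $q$ the last point of $\wh\pi_+$. By the triangle inequality,
\[
\tD(u',v')-\tD(u,v)\le\tD(u',p)-\tD(u,p)+\tD(q,v')-\tD(q,v).
\]
If $x_0$ is small, \eqref{eqn-local} shows that (G3) applies to $p$ and $q$. Subtract~\eqref{eqn-merge}, and use~\eqref{eqn-local} and (G2):
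\[
\Delta(u',v')-\Delta(u,v)\le\Delta(u',p)-\Delta(u,p)+\Delta(q,v')-\Delta(q,v)\le x\omega/20 .
\]
So $\Delta$ oscillates by at most $x\omega/20$ on $\pi_-\times\pi_+$. Since the gate is open, \eqref{eqn-trunc} gives $d'-d\le6\ep\omega$ at some pair in this set. As $\ep\le x^2$ and $d\ge\omega/2$ there, we conclude that
\begin{equation}\label{eqn-gate-gain}
d'\le d+x\omega/10\le(1+x)d-2x\omega/5\qquad\text{on }\pi_-\times\pi_+ .
\end{equation}

\step{Step 2: a $d$-geodesic passes many gates.}
Let $(u,v)$ be a short pair, let $P$ be a $d$-geodesic joining it, and put $T=d(u,v)$ and $\sW=W_s(u)+W_s(v)$. We claim that, with $c_1=c_0/32$,
\begin{equation}\label{eqn-better}
d'(u,v)\le\big(1+(1-c_1)x\big)T+xs^{\beta/4}\sW .
\end{equation}
If $|u-v|\le20\sigma$, then $T\le s^{\beta/2}\sW$ by Lemma~\ref{lem-basic}(b), and the hypothesis suffices. Otherwise let $z_\pm$ be points of $\sigma\ZZ^2$ nearest to $u$ and $v$. By Lemma~\ref{lem-basic}(c) and the hypothesis,
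\[
D(K_-,K_+)\ge(1-x)T-2s^{\beta/2}\sW .
\]

We next find a path $\wh P$ from $K_-$ to $K_+$, of $D$-length at most $(1+2x)T$, which stays within distance $\varrho\ell$ of $P$. Here $\varrho$ is the smaller of the radii of $U_\pm$. If $d=D$, take $\wh P=P$.

If $d=\tD$, consider the part of $P$ from its last exit from $B_{\sigma/2}(u)$ to its next visit to $\ol{B_{\sigma/2}(v)}$. Cut it at $s^{7/2}$-thin points $u_i$, and join consecutive $u_i$ by $D$-geodesics. The length bound follows from the hypothesis and~\eqref{eqn-cut}. By Lemma~\ref{lem-basic}(b) and (R3), $D(u_i,u_{i+1})\le s^{\beta/10}w_\ell(u_i)$. By (R1), the $D$-geodesic from $u_i$ to $u_{i+1}$ therefore stays in $B_{\varrho\ell}(u_i)$.

If $x_0\le c_0/8$, Proposition~\ref{prop-gates} now gives
\[
\Phi(\wh P)\ge\pen\,\Phi(\wh P)\ge c_0T/2-4s^{\beta/2}\sW .
\]

\step{Step 3: summation.}
For each open gate $y$ used by $\wh P$, the geodesic $P$ hits the doubles of both balls $y+\ell U_\pm$. So it contains a segment between the two loops $\pi_\pm$ of that gate. By Step 1, this segment lies in $B_{3\ell/4}(y)$. One of the four cosets of $2\ell\ZZ^2$ carries at least a quarter of $\Phi(\wh P)$, and the corresponding segments are disjoint.

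Use~\eqref{eqn-gate-gain} on these segments and the hypothesis on the remaining parts of $P$. The weights at the two ends of a segment cost at most $x\omega_y/500$. Hence
\[
d'(u,v)\le(1+x)T-x\Phi(\wh P)/16+xs^{3\beta}\sW ,
\]
which proves~\eqref{eqn-better}.

\step{Step 4: changing the normalization.}
For the other ordering, the hypothesis gives $d(u,v)\le(1+x)d'(u,v)+xs^{3\beta}\sW$. Choose $\kappa'=\kappa(1+c_1x/2)^{\pm1}$, with the sign for which the ratio $d'/d$ is multiplied by $1+c_1x/2$. Then both orderings satisfy~\eqref{eqn-compare} for all short pairs, with constant $(1-c_1/3)x$. \qed

\subsection{Proofs of main theorems}

\begin{proof}[Proof of Theorem~\ref{thm-rate}]
Let $\alpha_0$ be the exponent in Proposition~\ref{prop-main}, and put $\rho=\ep^{-\alpha_0}$. The following three statements hold with probability $1-O(\ep^c)$.

First, $2d(\aro A_{R,2R})<d(\acr A_{\rho/2,\rho})$ for $d=D$ and $d=\mathbf D^\ep$. This follows from (F4), \eqref{eqn-scale} and $Q>0$. It confines geodesics between points of $B_R$ to $B_\rho$.

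Second, for all $u,v\in B_R$,
\[
|\mathbf D^\ep(u,v)-D(u,v)|\le\ep^{\alpha_0}\big(D(u,v)+W_1(u)+W_1(v)\big).
\]
This is Proposition~\ref{prop-main} for $\ep/\rho$, rescaled by $\rho$. The value of $s$ there satisfies $\rho s\le1$, so $W_{\rho s\vee\ep}\le W_1$.

Third, $D(u,v)\le\ep^{-\alpha_0/2}(W_1(u)+W_1(v))$ for all $u,v\in B_R$, by Lemma~\ref{lem-basic}(a) and (b). The same holds with any smaller positive exponent. This proves~\eqref{eqn-rate} for a single $\ep$.

Apply this to $\ep_k=k^{-M}$, with $M>2/c$. The field $\ep\partial_\ep h_\ep^*(z)$ is smooth and Gaussian, and its law is invariant under translations and scalings. So, outside an event of probability smaller than any power of $1/k$, it is bounded by $k^{1/4}$ for $\ep\in[\ep_{k+1},\ep_k]$ and $|z|\le\ep_k^{-\alpha_0}$. The length elements of $\mathbf D^\ep$ and $\mathbf D^{\ep_k}$ then agree on this disk up to a factor $1+k^{-1/2}$. By the first statement above, so do the distances between points of $B_R$. Summing the failure probabilities over those $k$ with $\ep_{k+1}\le\delta$ proves the theorem, for a small enough $\alpha$.
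\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-conv}]
The first assertion is part of Proposition~\ref{prop-main}. By Theorem~\ref{thm-rate}, a.s.\ $\mathbf D^\ep\to D$ uniformly on $\pi\times\pi'$, for any two thin loops $\pi,\pi'$. Conditions (A) and (B) are trivial for $u=v$. So let $u\ne v$, and surround these points by small thin loops $\pi$ and $\pi'$.

If $(u_\ep,v_\ep)\to(u,v)$, then $\liminf\mathbf D^\ep(u_\ep,v_\ep)\ge D(\pi,\pi')$. Shrinking the loops and using lower semicontinuity gives (A). This also gives (B) when $D(u,v)=\infty$.

If $D(u,v)<\infty$, a geodesic from $u$ to $v$ meets the loops at points $u'$ and $v'$, and $\mathbf D^\ep(u',v')\to D(u',v')\le D(u,v)$. Shrinking the loops slowly as $\ep\to0$, and using (A), gives (B).
\end{proof}

\appendix
\section{Appendix: Gaussian estimates}\label{sec-app}

By the Cameron--Martin formula, if $f\in C_c^\infty$ and $Z\ge0$ is a function of the field modulo additive constant, then
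\begin{equation}\label{eqn-cm}
\EE\big[\one_{\{|(h,f)_\nabla|\le\Lambda\}}Z(h-f)\big]\le e^{\Lambda+\|f\|_\nabla^2/2}\,\EE[Z(h)].
\end{equation}
The Dirichlet norm $\|f\|_\nabla$ is invariant under scaling.

\begin{lem}\label{lem-holder}
If $E_1,\dots,E_n$ are local to disjoint balls $O_1,\dots,O_n$, then $\PP[\bigcap_iE_i]\le\prod_i\PP[E_i]^{1/2}$.
\end{lem}
\begin{proof}
For a test function $\phi$ of mean zero, $\operatorname{Var}(h,\phi)^{1/2}=\sup\{\int g\phi:\|g\|_\nabla\le1\}$. Extending $g|_{O_i}$ to the plane by inversion in $\partial O_i$ doubles its Dirichlet energy. So for $\phi_i$ of mean zero supported in $O_i$,
\[
\int g\phi_i\le\sqrt2\,\|g|_{O_i}\|_\nabla\operatorname{Var}(h,\phi_i)^{1/2}.
\]
By the Cauchy--Schwarz inequality, $\operatorname{Var}\sum_i(h,\phi_i)\le2\sum_i\operatorname{Var}(h,\phi_i)$.

We now use~\cite[Theorem 1(i)]{CDP}. It says that if the covariance matrix of jointly Gaussian vectors $Y_1,\dots,Y_n$ is at most twice its block-diagonal part, then $\EE\prod_if_i(Y_i)\le\prod_i\EE[f_i(Y_i)^2]^{1/2}$ for all $f_i\ge0$. This proves the lemma for events depending on finitely many test functions. The general case follows by approximation.
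\end{proof}

\begin{lem}\label{lem-cond}
Let $F$ be local to $B_1$, and let $\mathfrak h$ be the harmonic extension of $h$ into $B_2$. Let $q(\mathfrak h)$ be the conditional probability of $F$ given the field outside $B_2$. Suppose $\mathfrak h$ has oscillation at most $\Lambda$ on $B_{3/2}$. Then $q(\mathfrak h)\le C_\Lambda\PP[F]^{1/2}$. If $\PP[F]\ge p$, then also $q(\mathfrak h)\ge c_{\Lambda,p}>0$.
\end{lem}
\begin{proof}
Suppose $\mathfrak h_1$ and $\mathfrak h_2$ both have oscillation at most $\Lambda'$ on $B_{3/2}$. On $B_1$, their difference is a constant plus a function in $C_c^\infty(B_2)$ of Dirichlet norm at most $C\Lambda'$. The Markov property, the Cameron--Martin formula and the Cauchy--Schwarz inequality give $q(\mathfrak h_1)\le C_{\Lambda'}q(\mathfrak h_2)^{1/2}$.

For the upper bound, choose $\Lambda'\ge\Lambda$ so that the oscillation is at most $\Lambda'$ with probability at least $1/2$. Some $\mathfrak h_2$ with this oscillation has $q(\mathfrak h_2)\le2\PP[F]$. For the lower bound, make this probability at least $1-p/2$. Then some such $\mathfrak h_1$ has $q(\mathfrak h_1)\ge p/2$.
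\end{proof}

\end{document}
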